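\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}

\def\e{\varepsilon}
\def\b{\beta}
\def\g{\gamma}
\def\l{\lambda}
\def\z{\zeta}
\def\k{\kappa}
\def\D{\Delta}
\def\om{\omega}
\def\Om{\Omega}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\E{\mathbb E}
\def\T{\mathbb T}
\def\O{\mathcal O}
\def\M{\mathcal P}
\def\Mb{\overline{\mathcal P}}
\def\Re{\operatorname{Re}}

\begin{document}
\title{Nowhere analyticity for some random walks and some random ferromagnets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider biased random walks on Galton--Watson trees with bounded offspring.
We show that the speed is analytic in the offspring law but that, for almost
every law, it is nowhere analytic in the bias between the smallest positive
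offspring number and the mean. For almost every subcritical density of bonds,
the free energy of the dilute Ising model in zero field is likewise nowhere
analytic in the temperature below the Griffiths temperature.
\end{abstract}
\maketitle

\section{Introduction}

Let $p$ be a finitely supported probability on the nonnegative integers, with
mean $m(p)>1$, and consider the Galton--Watson tree with offspring law $p$,
conditioned to be infinite. For $\l>0$, the $\l$-biased random walk $(X_n)$
goes from a vertex with $k$ children to its parent with probability
$\l/(\l+k)$ and to each child with probability $1/(\l+k)$. For $\l<m(p)$ the
walk is transient (\cite{Ly}) and the speed
$$ v(\l,p)\;:=\;\lim_n\frac{|X_n|}{n} $$
exists and is almost surely constant (\cite{LPP1}). Lyons, Pemantle and Peres
ask whether $v$ is a real analytic function of $\l$ (\cite{LPP2}). We look for
the set of biases at which it is.

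Fix a finite set $B$ of nonnegative integers, at least two of which are
positive. Let $d$ be its smallest positive element, $D$ its largest element and
$\M(B)$ the open simplex of probabilities with support $B$. We view $\M(B)$
inside the complex hyperplane $\mathcal H=\{q\in\C^B:\sum q_k=1\}$. A subset of
$\mathcal H$ is pluripolar if some plurisubharmonic function, not identically
$-\infty$, equals $-\infty$ on it. A pluripolar subset of $\M(B)$ has Lebesgue
measure zero in $\M(B)$, and it has Hausdorff dimension zero if $|B|=2$.

\begin{theo}\label{main}
There is a pluripolar set $E\subset\M(B)$ such that, for $p\in\M(B)\setminus E$,
the function $\l\mapsto v(\l,p)$ is real analytic at no point of the interval
$[d,m(p))$.
\end{theo}

These singularities are not seen by any derivative: for every $p$, the speed is
$C^\infty$ on $(1,m(p))$ (Proposition \ref{smooth}). For fixed $\l$ in this
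range it is real analytic in $p$ (Proposition \ref{holo}). If $\min B\geq2$, it
is real analytic in $\l$ on $(0,d)$ (Proposition \ref{below}), so that Theorem
\ref{main} gives the exact domain of analyticity. Suppose for example that a
vertex has three children with probability $t$, and two otherwise. For $t$
outside a set of dimension zero, the speed is analytic on $(0,2)$, smooth on
$(0,2+t)$ and nowhere analytic on $[2,2+t)$. We do not know whether $E$ can be
taken empty, and the proof exhibits no particular $p$ outside $E$.

A\"id\'ekon (\cite{A}) expressed the speed by means of escape probabilities.
Bowditch and Tokushige proved that it is differentiable in $\l$ in the range
where a central limit theorem holds (\cite{BoT1}). Analyticity in the whole
ballistic regime was asserted in \cite{BoT2}, which has been retracted; by
Theorem \ref{main}, the assertion fails on whole intervals, even for trees in
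which every vertex branches. For the companion question of monotonicity, see
\cite{BFS}, \cite{MK}, \cite{Sc}.

Our starting point is the note \cite{Le}, where Ledrappier, continuing work of
Ruelle (\cite{R}) and Peres (\cite{P}), proves that the entropy and the drift on
a free group are analytic in the step distribution. He cuts trajectories at
barriers, obtains positive operators which contract a cone, and observes that
the contraction survives when the probabilities become complex. Here the
barriers are the generations of the tree. Passing one of them acts on Laplace
transforms of escape probabilities by an increasing concave map, which contracts
near its fixed point in a cone of positive functions. We deduce that $v$ is
holomorphic in $p$, up to the boundary of the simplex.

We then turn this regularity in $p$ against regularity in $\l$. By an argument
of Bernstein and Siciak (\cite{Si}), analyticity in $\l$ for a non-pluripolar
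set of laws would spread to a neighborhood of the law of the $D$-ary tree. All
Taylor coefficients in $p$ at this law would then be holomorphic in one disc of
the $\l$-plane. These coefficients are built from trees with finitely many
defects. Montel's theorem provides poles in the disc, and the main point is to
show that they do not cancel. Montel's theorem is used in the same spirit, for
zeros of partition functions, in \cite{PR} and \cite{Re}. Testing a function of
two variables by the poles of its coefficients is an idea of Guttmann and Enting
(\cite{GE}).

\

The second half of the argument is not tied to trees. Keep each edge of
$\Z^\nu$, $\nu\geq2$, independently with probability $p$, and consider the Ising
model without external field, at inverse temperature $J$, on the resulting
graph. Its free energy is the limit, along increasing cubes $\Lambda$,
$$ \Psi(J,p)\;:=\;\lim_\Lambda\frac1{|\Lambda|}\,\E\ln
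\sum_{\sigma\in\{\pm1\}^\Lambda}
\exp\Big(J\sum_{xy\subset\Lambda\ \mathrm{kept}}\sigma_x\sigma_y\Big). $$
Let $p_c$ be the threshold of bond percolation and $J_c$ the critical point of
the undiluted model.

\begin{theo}\label{ising}
There is a set $E\subset(0,p_c)$ of zero logarithmic capacity such that, for
$p\in(0,p_c)\setminus E$, the function $J\mapsto\Psi(J,p)$ is real analytic at
no point of $[J_c,\infty)$.
\end{theo}

Griffiths (\cite{Gr}, see also \cite{Su}) discovered that, for $J>J_c$, the
dilute model is not analytic in the {\it external field} at $0$. His argument
uses the fact that the zeros in the field lie on the Lee--Yang circle. The zeros
in the temperature are not confined to a curve, and we know of no earlier proof
of the corresponding statement in that variable. We do not treat $p\geq p_c$.

\

Below, $\Mb(B)$ is the closure of $\M(B)$, $\delta_k$ is the Dirac mass at $k$,
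and $C$ is a positive constant whose value can change between occurrences.

\section{Escape probabilities}\label{escape}

Attach a parent to the root of a tree, and let $\b$ be the probability that the
$\l$-biased walk started at the root never visits it. For a vertex $x$, let
$\b(x)$ be the same quantity for the subtree issued from $x$. By the Markov
property (see \cite{A}, Section 4.1),
\begin{equation}\label{rec}
\b(x)=\frac{S}{\l+S},\qquad S=\sum_{y\ \mathrm{child\ of}\ x}\b(y).
\end{equation}
Starting the recursion from the value $1$ at generation $n$, we get the
probability $\b^{(n)}$ of reaching that generation before the parent of the
root. It decreases to $\b$. In particular $\b$ is nonincreasing in $\l$. If, for
each $n\geq 1$, all vertices of generation $n-1$ have $k_n\geq1$ children, then
\begin{equation}\label{sph}
\frac1\b\;=\;\sum_{n\geq0}\frac{\l^n}{k_1\cdots k_n}.
\end{equation}
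For the $D$-ary tree and $\l<D$, this gives $\b=1-\l/D$.

Let $\b_0,\b_1,\dots$ be the escape probabilities of independent, unconditioned
Galton--Watson trees with law $p\in\Mb(B)$. By transience, $\E\b_0>0$ for
$\l<m(p)$.

\begin{theo}[\cite{A}, Theorem 1.1]
Assume $m(p)>1$ and $\l_c<\l<m(p)$, where $\l_c<1$ is the derivative of the
generating function of $p$ at the extinction probability. Then
\begin{equation}\label{speed}
v(\l,p)=\frac{\sum_k(k-\l)p_kw_k}{\sum_k(k+\l)p_kw_k},\qquad
w_k:=\E\,\frac{\b_0}{\l-1+\b_0+\dots+\b_k}.
\end{equation}
\end{theo}

For $1<\l<m(p)$, set
$$ g_k(\l,p):=\E\,\frac1{\l-1+\b_0+\dots+\b_k},\qquad
u_{\l,p}(s):=1-\E e^{-s\b_0}\quad(s>0). $$
Since the $\b_i$ are independent and identically distributed,
\begin{equation}\label{wg}
w_k=\frac{1-(\l-1)g_k}{k+1},\qquad
g_k=\int_0^\infty e^{-(\l-1)s}\big(1-u_{\l,p}(s)\big)^{k+1}\,ds .
\end{equation}

\begin{prop}\label{below}
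If $\min B\geq2$ and $p\in\M(B)$, then $v(\cdot,p)$ is real analytic on $(0,d)$.
\end{prop}

\begin{proof}
Here $\l_c=0$. Fix $\l_0\in(0,d)$ and $\e>0$ with $1-\l_0<\e<1-\l_0/d$. For $\l$
in a small complex disc around $\l_0$, we have $|\l|<(1-\e)(\Re\l+d\e)$. If
$\Re S\geq d\e$, it follows that $|1-S/(\l+S)|\leq1-\e$. By induction, the
$\b^{(n)}$ are holomorphic on this disc and satisfy $|1-\b^{(n)}|\leq1-\e$. By
Vitali's theorem the same holds for $\b$. The denominator in the definition of
$w_k$ has real part at least $\Re\l-1+\e$, which stays away from $0$ near
$\l_0$. So the $w_k$ are holomorphic near $\l_0$, and (\ref{speed}) applies.
\end{proof}

\section{Contraction and regularity in the offspring law}\label{contraction}

Write $\chi(s)=1-e^{-s}$, and let $\mathcal B$ be the Banach space of continuous
functions $h:(0,\infty)\to\C$ such that $h/\chi$ is bounded. For $h$ bounded and
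continuous, set
$$ K_\l h(s):=\sum_{j\geq1}e^{-s}\frac{s^j}{j!}
\int_0^\infty h(t)\,\frac{\l^jt^{j-1}e^{-\l t}}{(j-1)!}\,dt . $$
The operator $K_\l$ is positive and $K_\l1=\chi$. For $S\geq0$, it sends the
function $1-e^{-tS}$ to $1-e^{-sS/(\l+S)}$. For $q\in\mathcal H$, set
$$ F_q(x):=\sum_{k\in B}q_k\big(1-(1-x)^k\big),\qquad
T_{\l,q}h:=K_\l(F_q\circ h). $$
Then $(q,h)\mapsto T_{\l,q}h$ is a continuous polynomial map with values in
$\mathcal B$. For $p\in\Mb(B)$, the map $T_{\l,p}$ expresses one step of
(\ref{rec}) in terms of Laplace transforms. In particular it fixes $u_{\l,p}$.
By concavity of $x\mapsto1-e^{-sx}$, we have $u_{\l,p}\geq(\E\b_0)\chi$.

\begin{lem}\label{cone}
Let $p\in\Mb(B)$ with $m(p)>1$, and let $b>0$, $0<c\leq1$. There is
$\eta\in(0,1)$ with the following property. If $0<\l\leq b$ and $u$ is a fixed
point of $T_{\l,p}$ with $c\chi\leq u\leq1$, then
\begin{equation}\label{contr}
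K_\l\big(F_p'(u)\,u\big)\;\leq\;(1-\eta)\,u ,
\end{equation}
and $T_{\l,p}^nh\leq\big(1+(1-\eta)^n/c\big)u$ whenever $0\leq h\leq\chi$.
Consequently, $T_{\l,p}$ has at most one fixed point $u$ with values in $[0,1]$
and $\inf u/\chi>0$.
\end{lem}

\begin{proof}
The function $F=F_p$ maps $[0,1]$ into itself, vanishes at $0$, and is
increasing and strictly concave. Hence $u=K_\l F(u)\leq\chi$, and
$H(x):=F(x)-xF'(x)$ is increasing and positive on $(0,1]$. For $t\geq1$ we have
$u(t)\geq c/2$. Each of the gamma laws in the definition of $K_\l$ gives mass at
least $e^{-b}$ to $[1,\infty)$. With $\eta=e^{-b}H(c/2)$, we get
$$ u-K_\l\big(F'(u)u\big)=K_\l H(u)\geq\eta\chi\geq\eta u, $$
which is (\ref{contr}). If $0\leq h\leq1$ and $h\leq(1+a)u$ with $a\geq0$, then
$F(h)\leq F(u)+aF'(u)u$ by concavity, so that $T_{\l,p}h\leq(1+(1-\eta)a)u$. We
iterate, starting from $a=1/c$. Taking for $h$ a second fixed point gives
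$h\leq u$, and uniqueness follows by symmetry.
\end{proof}

If $I$ is a compact interval in $(1,m(p))$, Lemma \ref{cone} applies to all the
$u_{\l,p}$, $\l\in I$, with the same constants: we take $b=\max I$, and for $c$
the value of $\E\b_0$ at $\l=b$.

\begin{prop}\label{smooth}
For $p\in\Mb(B)$, the function $v(\cdot,p)$ is $C^\infty$ on $(1,m(p))$.
\end{prop}

\begin{proof}
Define $g_k^{(n)}$ like $g_k$, with $\b^{(n)}$ instead of $\b$. It is given by
the integral in (\ref{wg}), with $u_{\l,p}$ replaced by the larger function
$T_{\l,p}^n\chi$. By Lemma \ref{cone}, $|g_k^{(n)}-g_k|\leq C(1-\eta)^n$ on $I$.

Now let $\Re\l>1$ and $|\arg\l|<\pi/2n$. Write (\ref{rec}) as $1/\b=1+\l/S$. By
induction on $j\leq n$, either $\b^{(j)}$ vanishes identically, or it does not
vanish and $|\arg\b^{(j)}|\leq j|\arg\l|$. So $g_k^{(n)}$ is holomorphic in this
region and bounded by $1/(\Re\l-1)$. By Cauchy's inequalities its norm in
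$C^r(I)$ is $O(n^r)$. Interpolating between $C^0(I)$ and $C^{2r}(I)$, we see
that $g_k^{(n+1)}-g_k^{(n)}$ has norm $O(n^r(1-\eta)^{n/2})$ in $C^r(I)$. This
is summable for every $r$.
\end{proof}

\begin{prop}\label{holo}
Let $p\in\Mb(B)$ and let $I\subset(1,m(p))$ be a compact interval. There is a
ball $\O_p\subset\mathcal H$ centered at $p$ such that, for $\l\in I$:
\begin{enumerate}
\item $T_{\l,q}^nu_{\l,p}$ converges in $\mathcal B$, uniformly for $q\in\O_p$,
and the limit is $u_{\l,q}$ if $q\in\Mb(B)$;
\item the functions $g_k(\l,\cdot)$, $k\in B$, and $v(\l,\cdot)$ extend
holomorphically from $\O_p\cap\Mb(B)$ to $\O_p$.
\end{enumerate}
The extensions are measurable and bounded on $I\times\O_p$.
\end{prop}

\begin{proof}
Write $u=u_{\l,p}$ and use on $\mathcal B$ the equivalent norm
$\|h\|=\sup|h|/u$. We have $\|K_\l h\|\leq c^{-1}\sup|h|$. The differential of
$T_{\l,q}$ at $h$ is $\psi\mapsto K_\l(F_q'(h)\psi)$. For $(q,h)=(p,u)$ it is a
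positive operator, and by (\ref{contr}) its norm on the complex space
$\mathcal B$ is at most $1-\eta$. For $q$ near $p$ and $\|h-u\|\leq1$, we have
$$ \sup|F_q'(h)-F_p'(u)|\leq C\big(|q-p|+\|h-u\|\big),\qquad
\|T_{\l,q}u-u\|\leq C|q-p|, $$
with $C$ independent of $\l\in I$. We can therefore choose first $\e<1$, and
then $\O_p$, so that for $q\in\O_p$ the differential has norm at most $1-\eta/2$
on the ball $\|h-u\|\leq\e$, and $\|T_{\l,q}u-u\|\leq\e\eta/2$. Then $T_{\l,q}$
is a contraction of this ball into itself. The polynomials
$q\mapsto T^n_{\l,q}u$ converge uniformly to its fixed point, which is thus
holomorphic in $q$, and measurable in $\l$.

We may assume that $m(q)>\max I$ for $q\in\O_p\cap\Mb(B)$. For such $q$, the
fixed point has values in $[0,1]$ and is at least $(1-\e)c\chi$. By Lemma
\ref{cone} it is $u_{\l,q}$.

Formula (\ref{wg}) now extends $g_k$ and $w_k$, with bounds independent of
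$\l\in I$. At $q=p$ we have $w_k\geq c/(\l+k)$, so the denominator in
(\ref{speed}) is at least $c$. By Cauchy's inequalities its modulus is at least
$c/2$ on a smaller ball, independent of $\l$.
\end{proof}

\section{Separate analyticity}

The next statement is a form of the Bernstein--Siciak theorem (\cite{Si}). See
\cite{Kl} for the facts on plurisubharmonic functions used in the proof.

\begin{lem}\label{cross}
Let $I$ be a compact interval and $\Om\subset\C^n$ a connected open set. Let
$W(\l,q)$ be measurable on $I\times\Om$, holomorphic in $q$, and bounded on
$I\times K$ for each compact $K\subset\Om$. Assume that the set $E$ of those $q$
for which $W(\cdot,q)$ extends holomorphically to a neighborhood of $I$ is not
pluripolar. Then, for every $q_0\in\Om$, there are complex neighborhoods $U$ of
$I$ and $\O$ of $q_0$, and a holomorphic function on $U\times\O$ which, for each
$q\in\O$, agrees with $W(\cdot,q)$ almost everywhere on $I$.
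\end{lem}

\begin{proof}
Assume $I=[-1,1]$. The Chebyshev coefficients
$$ a_j(q)=\frac2\pi\int_0^\pi W(\cos\theta,q)\cos j\theta\,d\theta $$
are holomorphic and locally uniformly bounded on $\Om$. They decay exponentially
if $q\in E$. So $\varphi:=\limsup_j\frac1j\ln|a_j|$ is nonpositive, and negative
on $E$. Its upper semicontinuous regularization $\varphi^*$ is plurisubharmonic
or identically $-\infty$. By the theorem of Bedford and Taylor (\cite{BT}),
$\varphi^*=\varphi$ outside a pluripolar set. Hence $\varphi^*$ is negative at
some point, and by the maximum principle it is negative everywhere. By Hartogs'
lemma, there are $\e>0$ and a neighborhood $\O$ of $q_0$ on which
$|a_j|\leq Ce^{-\e j}$ for all $j$. The Chebyshev series then converges
uniformly on $U\times\O$, where $U$ is the interior of a thin ellipse with foci
$\pm1$.
\end{proof}

\section{Trees with finitely many defects}\label{defects}

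Let $\T$ be the regular tree of degree $D+1$, with distance $|x-y|$ and root
$o$. We order the $D+1$ children of $o$ and the $D$ children of every other
vertex. Given a set $\om\subset\T$ of marks, delete the last $D-d$ children of
each marked vertex, together with their descendants. Call $\T(\om)$ the
remaining tree and $A(\om)=\om\cap\T(\om)$ its set of defects. For $1<\l<D$, set
$$ \g(\om):=\Big(\l-1+\sum_{x}\b(x)\Big)^{-1}, $$
where $x$ runs over the children of $o$ in $\T(\om)$, and $\b(x)$ is computed in
$\T(\om)$. If $\om$ is finite, $\g(\om)$ is a rational function of $\l$.

A finite set $A\subset\T$ is called {\it admissible} if, for each $x\in A$, at
most $d+1$ components of $\T\setminus\{x\}$ meet $A$. The sets $A(\om)$, for
$\om$ finite, are admissible. So are the subsets of an admissible set and its
images under automorphisms of $\T$. For $\Re\l>0$, put
$$ \z=\frac{\sqrt\l}{D},\qquad \g_0=\frac{D}{D^2-\l},\qquad
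\k=\frac{(D-d)(D-\l)}{D^2-\l}. $$
For a finite set $A$, let $Z_A$ be the matrix $(\z^{|x-y|})_{x,y\in A}$ and let
$\D_A=\det(\mathrm{Id}-\k Z_A)$, with $\D_\emptyset=1$. For $x,y\in\T$, set
\begin{equation}\label{Y}
Y_A(x,y):=\z^{|x-y|}+\sum_{n\geq1}\k^n\sum_{x_1,\dots,x_n\in A}
\z^{|x-x_1|+|x_1-x_2|+\dots+|x_n-y|}.
\end{equation}
The series converges for $\l$ close to $D$, where $\k$ is small. Its sum is the
quotient by $\D_A$ of a polynomial in $\k$ and $\z$, and this defines $Y_A$ for
other values of $\l$. Closed paths in $\T$ have even length, so $\D_A$,
$Y_A(x,x)$ and $Y_A(x,y)^2$ are rational functions of $\l$.

\begin{lem}\label{green}
If $\om$ is finite, then $\g(\om)=\g_0\,Y_{A(\om)}(o,o)$.
\end{lem}

\begin{proof}
Both sides are rational, so we may take $\l<D$ close to $D$. Write $A=A(\om)$,
$V=\k/\g_0=(D-d)(1-\l/D)$ and
$$ L\psi(x)=(\l+D)\psi(x)-\sqrt\l\sum_{|y-x|=1}\psi(y). $$
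A direct computation gives $L(\g_0\z^{|\cdot-y|})=\mathbf 1_{\{y\}}$. By
(\ref{Y}), the positive function $\psi=\g_0Y_A(\cdot,o)$ satisfies
$L\psi=\mathbf 1_{\{o\}}+V\mathbf 1_A\psi$. Set
$b(x)=1-\sqrt\l\,\psi(x)/\psi(x_*)$ for $x\neq o$ with parent $x_*$, and
$S(x)=\sum_yb(y)-V\mathbf 1_A(x)$ for all $x$, the sum being over the children
of $x$ in $\T$. Dividing the equation at $x$ by $\psi(x)$, we find
$$ b(x)=\frac{S(x)}{\l+S(x)}\quad(x\neq o),\qquad
\frac1{\psi(o)}=\l-1+S(o). $$
If the subtree of $\T$ issued from $x\neq o$ does not meet $A$, then
$\psi(x)=\z\psi(x_*)$ and $b(x)=1-\l/D$. In particular, the deleted children of
a defect contribute exactly $V$ to the sum. Thus $b$ satisfies (\ref{rec}) on
$\T(\om)\setminus\{o\}$. It agrees with $\b$ far from $o$, hence on all of
$\T(\om)\setminus\{o\}$, and $\psi(o)=\g(\om)$.
\end{proof}

A segment which separates the defects is a barrier, and the dependence on its
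length is explicit.

\begin{lem}\label{split}
Let $A$ be the disjoint union of $A'$ and $A''$. Assume that every geodesic from
$A'\cup\{o\}$ to $A''$ passes through $x'$ and then through $x''$, where
$|x'-x''|=j$. Then
$$ Y_A(o,o)=Y_{A'}(o,o)+\frac{\z^{2j}R}{1-\z^{2j}X}, $$
where
$$ X=\big(Y_{A'}(x',x')-1\big)\big(Y_{A''}(x'',x'')-1\big),\qquad
R=Y_{A'}(o,x')^2\big(Y_{A''}(x'',x'')-1\big). $$
If $A'$ or $A''$ is empty, then $X=0$. Otherwise,
\begin{equation}\label{pos}
\frac{X}{(D-\l)^2}\ \text{ and }\ \frac{R}{D-\l}\
\text{ have finite positive limits as }\l\to D.
\end{equation}
\end{lem}

\begin{proof}
In (\ref{Y}), group the sequences $x_1,\dots,x_n$ according to their number $i$
of maximal runs in $A''$. Those with $i=0$ give $Y_{A'}(o,o)$. For $i\geq1$ the
segment is crossed $2i$ times. The initial and final runs in $A'$, which may be
empty, each give $Y_{A'}(o,x')$. The $i-1$ other runs in $A'$ each give
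$Y_{A'}(x',x')-1$, and the runs in $A''$ each give $Y_{A''}(x'',x'')-1$. The
total is $\z^{2j}R(\z^{2j}X)^{i-1}$. Finally,
$Y_A(x,x)-1=\k\sum_{y\in A}\z^{2|x-y|}+O(\k^2)$ as $\l\to D$, whence
(\ref{pos}).
\end{proof}

From now until the end of Section \ref{expansion}, $U$ is an open disc centered
at a point $\l_0\in(d,D)$ and contained in $\{\Re\l>1,\ |\l|<D\}$.

\begin{prop}\label{zero}
There is an admissible set $A$ such that $\D_A$ has a zero in $U$.
\end{prop}

\begin{proof}
Assume the contrary. By Lemma \ref{green}, no $\g(\om)$ with $\om$ finite has a
pole in $U$. Define $k_{n+1}=D$ if $k_1\cdots k_n\leq\l_0^n$ and $k_{n+1}=d$
otherwise, so that $k_1\cdots k_n/\l_0^n$ stays between two positive constants.
Let $f_h(\l)$ be the escape probability of the tree with successive offspring
numbers $k_1,\dots,k_h,D,D,\dots$. By (\ref{sph}), it is the rational function
given by
$$ \frac1{f_h}=\sum_{n=0}^h\frac{\l^n}{k_1\cdots k_n}
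+\frac{\l^h}{k_1\cdots k_h}\,\frac{\l}{D-\l}. $$
For real $\l\in U$, as $h\to\infty$, $f_h(\l)$ tends to $0$ if $\l>\l_0$ and to
a positive number if $\l<\l_0$. By the identity theorem, the family $(f_h)$ is
normal on no disc centered at $\l_0$.

For $i=0,1,2$, let $b_i$ be the escape probability of the tree with offspring
number $d$ during $i$ generations and $D$ afterwards. Choose $\om$, not
containing $o$, so that the first two children of $o$ carry the trees defining
$f_h$ and $b_i$, and the other children carry no marks. Then
$1/\g(\om)=f_h-\phi_i$, where $\phi_i=1-\l-b_i-(D-1)(1-\l/D)$. By (\ref{sph}),
the three numbers $\phi_i(\l_0)$ are distinct. On a small disc around $\l_0$,
the $\phi_i$ are therefore holomorphic with disjoint graphs, and each $f_h$
avoids these graphs. Apply the M\"obius transformation which sends
$\phi_0(\l),\phi_1(\l),\phi_2(\l)$ to $0,1,\infty$. Montel's theorem shows that
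$(f_h)$ is normal on this disc, a contradiction.
\end{proof}

We denote by $N\geq1$ the smallest cardinality of such a set $A$.

\section{Expansion at the regular tree}\label{expansion}

Let $p^t=(1-t)\delta_D+t\delta_d$. For $\om\subset\T\setminus\{o\}$, write
$\g_D(\om)=\g(\om)$ and $\g_d(\om)=\g(\om\cup\{o\})$. For $k=d,D$ and $\om$
finite, put
$$ \partial\g_k(\om):=\sum_{\om'\subset\om}(-1)^{|\om\setminus\om'|}\g_k(\om'), $$
and consider the series of rational functions
\begin{equation}\label{series}
c_{k,n}(\l):=\sum_{\om\subset\T\setminus\{o\},\ |\om|=n}\partial\g_k(\om).
\end{equation}

\begin{lem}\label{taylor}
If $1<\l<D$ and the series (\ref{series}) converges absolutely at $\l$, then its
sum is the coefficient of $t^n$ in the Taylor series of $g_k(\l,p^t)$ at $t=0$.
\end{lem}

\begin{proof}
Mark each vertex of generations $1,\dots,h$ independently with probability $t$.
The expectation of $\g_k$ is the polynomial
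$\sum_\om t^{|\om|}\partial\g_k(\om)$, the sum being over the subsets of these
generations. It is also the integral in (\ref{wg}), with $u_{\l,p}$ replaced by
$T^h_{\l,p^t}u_{\l,\delta_D}$. By Proposition \ref{holo}, these polynomials
converge to $g_k(\l,p^t)$ as $h\to\infty$, uniformly for small complex $t$.
Hence their coefficients converge.
\end{proof}

The following lemma will rule out cancellations.

\begin{lem}\label{cancel}
Let $\l_*\in U$ and $r\geq1$. For $1\leq i\leq r$, let $X_i,R_i$ be rational
functions satisfying (\ref{pos}), such that $X_i$ has a pole at $\l_*$. Then,
for any $L$, the function
\begin{equation}\label{sing}
\sum_{i=1}^r\sum_{j\geq L}\frac{D^j\z^{2j}R_i}{1-\z^{2j}X_i}
\end{equation}
is meromorphic on a punctured neighborhood of $\l_*$, and its poles accumulate
at $\l_*$.
\end{lem}

\begin{proof}
Write $\xi=\z^2=\l/D^2$, so that $0<D|\xi|<1$ on $U$. On a compact subset of $U$
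avoiding the poles of the $X_i$ and $R_i$, the series converges normally once
finitely many terms are removed. This gives the first assertion.

Let $e_i$ be the order of the pole of $X_i$ at $\l_*$. By Hurwitz's theorem, for
large $j$ the function $1/X_1-\xi^j$ has a zero $\l_j$, with $\l_j\to\l_*$.
Clearly $\l_j\neq\l_*$. For each $i$, there is at most one integer $j_i\geq L$
such that $\xi^{j_i}X_i=1$ at $\l_j$. Along a subsequence of values of $j$, the
set $\mathcal I$ of those $i$ for which $j_i$ exists is constant; it contains
$1$. For $i\in\mathcal I$ we have, at $\l_j$,
$$ X_1^{e_i}/X_i^{e_1}=\xi^{\,e_1j_i-e_ij}. $$
The left side has a finite nonzero limit at $\l_*$. So the exponent on the right
is bounded, and we may assume that it is constant. The equality then holds at
infinitely many points and is an identity between rational functions. By
(\ref{pos}), the left side has order $2(e_i-e_1)$ at $\l=D$, whereas the right
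side has order $0$. Hence $e_i=e_1$, and $a_i:=j_i-j$ is constant. Now
$\xi^{a_i}X_i=X_1$ holds at each $\l_j$, and so it holds identically.

It follows that the terms of (\ref{sing}) whose denominator vanishes at $\l_j$
add up to
$$ \frac{D^j\xi^jR}{1-\xi^jX_1},\qquad
R:=\sum_{i\in\mathcal I}(D\xi)^{a_i}R_i . $$
The rational function $R$ does not depend on $j$. It is not identically zero,
since $R/(D-\l)$ has a positive limit at $D$. So $R(\l_j)\neq0$ for large $j$ in
the subsequence, and $\l_j$ is a pole of (\ref{sing}).
\end{proof}

\begin{prop}\label{poles}
For $n\leq N$, the series (\ref{series}) converge absolutely outside a countable
subset of $U$. The functions $c_{D,n}$, $n\leq N$, are meromorphic on $U$. The
function $c_{d,N}$ is meromorphic outside a closed discrete subset of $U$, and
its poles accumulate at some point of $U$.
\end{prop}

\begin{proof}
The case $n=0$ is clear. Fix $k\in\{d,D\}$, $1\leq n\leq N$ and $\l_*\in U$. We
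describe the series near $\l_*$.

\

{\it Step 1: Shapes}

Consider the subtree spanned by $\om\cup\{o\}$. Call nodes the points of
$\om\cup\{o\}$ and the vertices of degree at least $3$ in this subtree. The
nodes cut it into $s\leq2n$ segments, of lengths $\ell=(\ell_1,\dots,\ell_s)$.
The {\it shape} of $\om$ consists of the rooted tree formed by the nodes and the
segments, the set of nodes which belong to $\om$ and, for each segment, the rank
of the child through which it leaves its end closest to $o$. There are finitely
many shapes. For a given shape, each $\ell\in\{1,2,\dots\}^s$ comes from exactly
$\prod_iD^{\ell_i-1}$ sets $\om$. For each $\om'\subset\om$, the shape
determines which nodes form the set $A$ of defects used in $\g_k(\om')$.

Fix a shape. In Lemma \ref{green}, replace $\z^{|x-y|}$, for nodes $x,y$, by the
product of variables $z_i$ attached to the segments between $x$ and $y$. We get
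a rational function $\Phi(\l,z)$, whose denominator is a product of determinants
$\D_A(\l,z)$ and of a power of $D^2-\l$. The contribution of the shape to
(\ref{series}) is
\begin{equation}\label{shape}
\sum_\ell\ \prod_iD^{\ell_i-1}\ \Phi(\l,\z^{\ell_1},\dots,\z^{\ell_s}).
\end{equation}
The function $\Phi$ is even in each $z_i$, since a closed path crosses each
segment an even number of times. Moreover, it vanishes for $z_i=0$. Indeed, some
point $y$ of $\om$ lies beyond the $i$th segment. Adding $y$ to $\om'$ changes
only defects beyond this segment, and these do not affect $Y_A(o,o)$ when
$z_i=0$. So the terms of $\partial\g_k$ cancel in pairs.

Let $\ell^0$ be a point of the compact space $\{1,2,\dots,\infty\}^s$, and let
$\mathcal J$ be the set of $i$ with $\ell_i^0=\infty$. A basis of neighborhoods
of $\ell^0$ is given by the boxes
$$ \{\ell:\ \ell_i=\ell_i^0\text{ for }i\notin\mathcal J,\quad
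\ell_i\geq L\text{ for }i\in\mathcal J\}. $$
If $\mathcal J$ is empty, the box is a point and gives a single rational term.

\

{\it Step 2: At least two long segments}

Assume $|\mathcal J|\geq2$. Removing the segments in $\mathcal J$ leaves at
least three pieces. These are the vertices of a tree, in which a piece
containing no point of $\om\cup\{o\}$ has degree at least $3$. A finite tree
with at least three vertices has at least three vertices of degree at most $2$.
So at least three pieces meet $\om\cup\{o\}$, and each piece contains at most
$n-1<N$ points of this set.

With the convention $\z^\infty=0$, the value of $\D_A(\l,z)$ at
$(\l_*,\z(\l_*)^{\ell^0})$ is the product of the determinants, at $\l_*$, of the
parts of $A$ in the different pieces. These parts are admissible, and the
product is not zero by the definition of $N$. Thus $\Phi$ is holomorphic near
this point, and by Step 1 it satisfies there
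$|\Phi|\leq C\prod_{i\in\mathcal J}|z_i|^2$. Since $D|\z|^2<1$, for $L$ large
the part of (\ref{shape}) indexed by the box converges normally near $\l_*$.

\

{\it Step 3: One long segment}

If $|\mathcal J|=1$, we call the box a ray. Apply Lemma \ref{split} to the
segment of variable length $j$. The terms $Y_{A'}(o,o)$ cancel by Step 1. Hence
the ray contributes a sum, over $\om'\subset\om$, of series
$$ (-1)^{|\om\setminus\om'|}\,C\g_0\sum_{j\geq L}
\frac{D^j\z^{2j}R}{1-\z^{2j}X}, $$
where $C>0$, and $X,R$ depend on $\om'$ but not on $j$. If $X$ is holomorphic at
$\l_*$, this series is meromorphic near $\l_*$. If $X$ has a pole at $\l_*$,
then $A'$ and $A''$ are nonempty and $\D_{A'}\D_{A''}$ vanishes at $\l_*$, so
that $|A|\geq N+1$. This forces $k=d$, $n=N$ and $\om'=\om$. In particular, the
sign is then positive and (\ref{pos}) holds.

\

{\it Step 4: A ray with a pole}

Let $A$ be admissible with $|A|=N$, and assume that $\D_A(\l_*)=0$. After an
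automorphism, $o$ belongs to $A$ and at most one component of $\T\setminus\{o\}$
meets $A$. Take $y$ in another component. Since $d\geq1$, the set $A\cup\{y\}$
is admissible. After a further automorphism fixing $o$, marking this set deletes
none of its points. Take $k=d$, $\om=(A\setminus\{o\})\cup\{y\}$, and consider
the ray obtained by varying the length of the segment from $o$ to $y$. For
$\om'=\om$ we have $A'=A$, $A''=\{y\}$ and
$$ X=\big(Y_A(o,o)-1\big)\frac{\k}{1-\k},\qquad
1+\k Y_A(o,o)=(\mathrm{Id}-\k Z_A)^{-1}(o,o)
=\frac{\D_{A\setminus\{o\}}}{\D_A}. $$
Neither $\k$ nor $\D_{A\setminus\{o\}}$ vanishes in $U$. So $X$ has a pole at
$\l_*$.

\

{\it Step 5: Conclusion}

Cover $\{1,2,\dots,\infty\}^s$ by finitely many of the above boxes; we may
include any prescribed ray. Rays with different limit points $\ell^0$ become
disjoint when $L$ is increased. So the indices of (\ref{shape}) split into a
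finite set, finitely many disjoint rays, and a set over which the series
converges normally near $\l_*$. Sum over the shapes. Near $\l_*$, the series
(\ref{series}) converges absolutely outside a countable set, and $c_{k,n}/\g_0$
is the sum of a meromorphic function and of an expression (\ref{sing}), with
$r\geq0$. By Step 3, $r=0$ unless $(k,n)=(d,N)$. By Step 4, for $(k,n)=(d,N)$
there is a point $\l_*\in U$ at which $r\geq1$. Lemma \ref{cancel} completes the
proof.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{ising}}

\begin{proof}[Proof of Theorem \ref{main}]
Let $I\subset(d,D)$ be a compact interval with distinct rational endpoints. Let
$E_I$ be the set of $p\in\M(B)$ such that $m(p)>\max I$ and $v(\cdot,p)$ is
analytic at each point of $I$. The points of analyticity of a function form an
open set, and a countable union of pluripolar sets is pluripolar. It is
therefore enough to show that $E_I$ is pluripolar. Assume it is not.

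The set $\Sigma=\{p\in\Mb(B):m(p)>\max I\}$ is convex, has nonempty interior in
the real hyperplane, and contains $\delta_D$. Let $\Om$ be the union of the
balls $\O_p$, $p\in\Sigma$, of Proposition \ref{holo}. It is connected. If two
of these balls meet, their intersection is convex and meets the segment joining
their centers, so it contains a real open subset of $\Sigma$. Hence the
extensions of $v$ agree, and they define a function on $I\times\Om$ to which
Lemma \ref{cross} applies.

Take $q_0=\delta_D$, and recall that $v(\cdot,p^t)$ is continuous by Proposition
\ref{smooth}. We find that $v(\l,p^t)$, given for real $\l$ and small $t\geq0$,
extends holomorphically to $U\times\{|t|<\e\}$, where $U$ is a small disc
centered at the midpoint of $I$. For $t=0$ it equals $(D-\l)/(D+\l)$. After
reducing $U$ and $\e$, the function $M=\l(1+v)/(1-v)$ is holomorphic, omits the
value $d$, and equals $D$ for $t=0$. So
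$$ \rho(\l,t):=\frac{(1-t)(D-M)}{t\,(M-d)}=\sum_{n\geq0}\rho_n(\l)\,t^n $$
is holomorphic as well. We now fix $U$, small enough for Section \ref{defects},
and the corresponding integer $N$.

For real $\l\in U$ and small $t>0$, formula (\ref{speed}) reads
$t(M-d)w_d=(1-t)(D-M)w_D$, that is, $w_d=\rho\,w_D$. Compare the coefficients of
$t^N$, using (\ref{wg}), Lemma \ref{taylor} and Proposition \ref{poles}. For all
but countably many real $\l\in U$, we obtain
$$ c_{d,N}=\frac{d+1}{D+1}
\Big(\sum_{n=0}^N\rho_{N-n}\,c_{D,n}-\frac{\rho_N}{\l-1}\Big). $$
The right side is meromorphic on $U$. The complement of a closed discrete subset
of $U$ is connected, so the equality holds wherever $c_{d,N}$ is meromorphic.
Thus the poles of $c_{d,N}$ do not accumulate in $U$, contrary to Proposition
\ref{poles}.
\end{proof}

\

We turn to the Ising model. Set $\tau=\tanh J$ and $\tau_c=\tanh J_c$. For a
finite subgraph $G$ of $\Z^\nu$, let $Q_G(\tau)$ be the average over all spin
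configurations of $\prod_{xy\in G}(1+\tau\sigma_x\sigma_y)$, and let
$\langle\cdot\rangle_G$ be the corresponding Gibbs expectation. By Griffiths'
inequalities, $\langle\sigma_x\sigma_y\rangle_G$ is nonnegative, is
nondecreasing in each coupling, and is at least
$\langle\sigma_x\sigma_z\rangle_G\langle\sigma_z\sigma_y\rangle_G$. Proposition
\ref{zero} is replaced by the following statement.

\begin{prop}\label{fisher}
Every disc $U$ centered at a point $\tau_0\in(\tau_c,1)$ contains a zero of some
polynomial $Q_G$.
\end{prop}

\begin{proof}
Assume the contrary, with $U\subset\{0<|\tau|<1\}$. Let $e_1,e_2$ be the first
two basis vectors, $x=0$ and $y=e_1$. Define $G_n$ by removing from the cube
$[-4n,4n]^\nu$ the edges $\{z,z+e_1\}$ with $z_1=0$ and $|z|_\infty\leq n$, and
all the edges at the vertices $e_2$ and $e_1+e_2$. Let $H$ be obtained by
keeping each edge of $G_n$ independently with probability $r$, and set
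$$ f_n(\tau,r):=\E\,\langle\sigma_x\sigma_y\rangle_H . $$

{\it Step 1: Exponential decay does not depend on $\tau\in U\cap\R$}

We can add to $H$ the edge $xy$, or the path $x,e_2,e_1+e_2,y$. This multiplies
$Q_H$ by $1+\tau\langle\sigma_x\sigma_y\rangle_H$ or by
$1+\tau^3\langle\sigma_x\sigma_y\rangle_H$. So the functions
$\langle\sigma_x\sigma_y\rangle_H$ are holomorphic on $U$ and avoid the distinct
values $-\tau^{-1}$ and $-\tau^{-3}$. At $\tau_0$ they lie in $[0,1]$. By
Montel's theorem they are locally bounded on $U$, uniformly in $n$ and $H$, and
so are the $f_n(\cdot,r)$. Suppose that $f_n(\tau,r)$ decays exponentially in
$n$ for one real $\tau\in U$. By monotonicity it does so uniformly on an
interval, and by the two-constants theorem it does so at every point of $U$. We
then say that $r$ is good.

\

{\it Step 2: The value $r=1$ is good}

A path from $x$ to $y$ in $G_n$ has at least $n$ edges. So
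$f_n(\tau_0,r)\leq(2\nu r)^n$, and small values of $r$ are good. We now trade
density for temperature, in the manner of \cite{ACCN}. As a function of the
parameter $\tau_e$ of one edge, the other parameters being fixed in $[0,1)$, a
two-point function has the form $a_0+a_1\tau_e/(1+a_2\tau_e)$, with $a_1\geq0$
and $0\leq a_2\leq1$. Choose $\tau_1\in U$ with $\tau_1>\tau_0$, and put
$\theta=\tau_0(1+\tau_1)/\big(\tau_1(1+\tau_0)\big)<1$. For $0\leq a_2\leq1$,
$$ \frac{r\,\tau_0}{1+a_2\tau_0}\;\leq\;\frac{\theta r\,\tau_1}{1+a_2\tau_1}. $$
Changing the laws of the edges one at a time, we get
$f_n(\tau_0,r)\leq f_n(\tau_1,\theta r)$. So $r$ is good whenever $\theta r$ is,
and by iteration $1$ is good.

\

{\it Step 3: The value $r=1$ is not good}

Let $\Lambda=[-k,k]^\nu$, $k\geq2$. By the Simon--Lieb inequality (\cite{Li}),
the condition $\sum_{|z|_\infty=k}\langle\sigma_0\sigma_z\rangle_\Lambda<1$
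implies exponential decay of the two-point function on $\Z^\nu$. So it fails at
$\tau_0>\tau_c$. By symmetry, each face of $\Lambda$ contains a point $z$ with
$\langle\sigma_0\sigma_z\rangle_\Lambda\geq(2k+1)^{-\nu}$. By reflection, if two
translates of $\Lambda$ contained in $G_n$ share a face, the correlation between
their centers is at least $(2k+1)^{-2\nu}$.

Let $n\geq2k$ be a multiple of $k$. Place such translates along the polygonal
line through $-2ke_1$, $-2ke_1+2ne_2$, $2ke_1+2ne_2$ and $2ke_1$. They are
contained in $G_n$. Join $x$ and $y$ to the two ends by straight paths.
Griffiths' inequalities give
$$ f_n(\tau_0,1)\;\geq\;\tau_0^{4k}\,(2k+1)^{-2\nu(2n/k+2)}. $$
Since $k$ is arbitrary, $f_n(\tau_0,1)$ does not decay exponentially. This
contradicts Step 2.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ising}]
The logarithm of $Q_G$ is additive over connected components, and for $p<p_c$
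all clusters are finite. Hence $\Psi=\ln2+\nu p\ln\cosh J+W(\tau,p)$, where
\begin{equation}\label{clusters}
W(\tau,p)=\sum_{G}p^{e(G)}(1-p)^{b(G)}\,\frac{\ln Q_G(\tau)}{|G|}.
\end{equation}
The sum is over the finite connected subgraphs $G$ containing $0$. Here $|G|$
and $e(G)$ are the numbers of vertices and edges of $G$, and $b(G)$ is the
number of other edges touching $G$. We have $e(G)+b(G)\leq2\nu|G|$ and
$0\leq\ln Q_G\leq\nu|G|\ln2$ for $0\leq\tau\leq1$.

For $0<p_0<p_c$, the size of the cluster of $0$ has an exponential tail
(\cite{Gri}, Theorem 6.75). As in Kesten's argument for analyticity below $p_c$
(\cite{Gri}, Section 6.4), it follows that (\ref{clusters}) converges uniformly
for $\tau\in[0,1]$ and complex $p$ near $p_0$. The same holds near $p_0=0$,
because $e(G)\geq|G|-1$ and there are at most $C^n$ graphs with $|G|=n$. So $W$
is holomorphic in $p$ on a connected neighborhood of $[0,p_c)$, and it is
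jointly continuous.

Let $I\subset(\tau_c,1)$ be a compact interval with distinct rational endpoints.
In one variable, the pluripolar sets are the sets of zero logarithmic capacity.
As before, it is enough to show that the set of $p\in(0,p_c)$ for which
$W(\cdot,p)$ is analytic on $I$ is of this kind. If it is not, Lemma
\ref{cross}, with $q_0=0$, shows that all the Taylor coefficients $W_n(\tau)$ of
$W$ at $p=0$ are holomorphic on one disc $U$ centered at the midpoint of $I$.

By Proposition \ref{fisher}, some $Q_G$ has a zero $\tau_*\in U$. Choose $G$
with $n=e(G)$ minimal; we may assume that $G$ is connected and contains $0$. By
(\ref{clusters}), $W_n$ is a finite linear combination of the $\ln Q_{G'}$ with
$e(G')\leq n$, in which those with $e(G')=n$ have positive coefficients. The
rational function $W_n'$ therefore has a positive residue at $\tau_*$. This is
impossible, since $W_n$ is holomorphic on $U$.
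\end{proof}

\small
\begin{thebibliography}{ACCN}
\bibitem[{\bf A}]{A} E. A\"id\'ekon, Speed of the biased random walk on a Galton--Watson tree, {\em Probab. Theory Related Fields,} {\bf 159} (2014), 597--617.
\bibitem[{\bf ACCN}]{ACCN} M. Aizenman, J. T. Chayes, L. Chayes and C. M. Newman, The phase boundary in dilute and random Ising and Potts ferromagnets, {\em J. Phys. A,} {\bf 20} (1987), L313--L318.
\bibitem[{\bf BT}]{BT} E. Bedford and B. A. Taylor, A new capacity for plurisubharmonic functions, {\em Acta Math.,} {\bf 149} (1982), 1--40.
\bibitem[{\bf BFS}]{BFS} G. Ben Arous, A. Fribergh and V. Sidoravicius, Lyons--Pemantle--Peres monotonicity problem for high biases, {\em Comm. Pure Appl. Math.,} {\bf 67} (2014), 519--530.
\bibitem[{\bf BoT1}]{BoT1} A. Bowditch and Y. Tokushige, Differentiability of the speed of biased random walks on Galton--Watson trees, {\em ALEA Lat. Am. J. Probab. Math. Stat.,} {\bf 17} (2020), 609--642.
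\bibitem[{\bf BoT2}]{BoT2} A. Bowditch and Y. Tokushige, The speed of a biased random walk on a Galton--Watson tree is analytic, {\em Electron. Commun. Probab.,} {\bf 25} (2020), no. 65 (retracted).
\bibitem[{\bf Gr}]{Gr} R. B. Griffiths, Nonanalytic behavior above the critical point in a random Ising ferromagnet, {\em Phys. Rev. Lett.,} {\bf 23} (1969), 17--19.
\bibitem[{\bf Gri}]{Gri} G. Grimmett, Percolation, second edition, Springer, Berlin (1999).
\bibitem[{\bf GE}]{GE} A. J. Guttmann and I. G. Enting, Solvability of some statistical mechanical systems, {\em Phys. Rev. Lett.,} {\bf 76} (1996), 344--347.
\bibitem[{\bf Kl}]{Kl} M. Klimek, Pluripotential theory, Oxford University Press (1991).
\bibitem[{\bf Le}]{Le} F. Ledrappier, Analyticity of the entropy for some random walks, {\em Groups Geom. Dyn.,} {\bf 6} (2012), 317--333.
\bibitem[{\bf Li}]{Li} E. H. Lieb, A refinement of Simon's correlation inequality, {\em Comm. Math. Phys.,} {\bf 77} (1980), 127--135.
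\bibitem[{\bf Ly}]{Ly} R. Lyons, Random walks and percolation on trees, {\em Ann. Probab.,} {\bf 18} (1990), 931--958.
\bibitem[{\bf LPP1}]{LPP1} R. Lyons, R. Pemantle and Y. Peres, Biased random walks on Galton--Watson trees, {\em Probab. Theory Related Fields,} {\bf 106} (1996), 249--264.
\bibitem[{\bf LPP2}]{LPP2} R. Lyons, R. Pemantle and Y. Peres, Unsolved problems concerning random walks on trees, {\it in} Classical and Modern Branching Processes, K. Athreya and P. Jagers, eds., Springer, New York (1997), 223--238.
\bibitem[{\bf MK}]{MK} M. Mandarapu and S. Kunkunuru, A computer-assisted proof of speed monotonicity for the biased random walk on a Galton--Watson tree beyond the known range, arXiv:2609.29894.
\bibitem[{\bf P}]{P} Y. Peres, Domains of analytic continuation for the top Lyapunov exponent, {\em Ann. Inst. H. Poincar\'e Probab. Statist.,} {\bf 28} (1992), 131--148.
\bibitem[{\bf PR}]{PR} H. Peters and G. Regts, On a conjecture of Sokal concerning roots of the independence polynomial, {\em Michigan Math. J.,} {\bf 68} (2019), 33--55.
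\bibitem[{\bf Re}]{Re} G. Regts, Absence of zeros implies strong spatial mixing, {\em Probab. Theory Related Fields,} {\bf 186} (2023), 621--641.
\bibitem[{\bf R}]{R} D. Ruelle, Analyticity properties of the characteristic exponents of random matrix products, {\em Advances in Math.,} {\bf 32} (1979), 68--80.
\bibitem[{\bf Sc}]{Sc} F. Schwarzfischer, A proof of the Lyons--Pemantle--Peres monotonicity conjecture for high offspring laws, arXiv:2611.25882.
\bibitem[{\bf Si}]{Si} J. Siciak, Separately analytic functions and envelopes of holomorphy of some lower dimensional subsets of $\C^n$, {\em Ann. Polon. Math.,} {\bf 22} (1969), 145--171.
\bibitem[{\bf Su}]{Su} A. S\"ut\H{o}, Weak singularity and absence of metastability in random Ising ferromagnets, {\em J. Phys. A,} {\bf 15} (1982), L749--L752.
\end{thebibliography}
\end{document}
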